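\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
\newtheorem{rem}[teo]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\conv}{conv}
\numberwithin{equation}{section}

\title{Global existence with multiplicity one for the anisotropic curve shortening flow of planar networks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the anisotropic curve shortening flow of a planar network with fixed endpoints, any number of junctions and cells, and any surface tensions satisfying the strict triangle inequality. We show that every embedded network has an evolution for all times, through all singularities, which at almost every time is again a finite embedded network of multiplicity one satisfying Herring's condition. At these times the flow is smooth near every arc and every triple junction, and the number of cells never increases. For equal surface tensions the only other junctions are crossings of two curves. As a consequence, planar multiphase curvature flow has global BV solutions starting from every finite network, with no assumption on convergence of energies or on multiplicities.
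\end{abstract}

\section{Introduction}
A network $\Gamma$ of curves divides a planar domain into cells. In the model of Mullins \cite{Mu} these are the grains of a polycrystal. Each cell carries a phase, an arc $a$ between the phases $i$ and $j$ has a surface tension $\sigma_a=\sigma_{ij}$, and the energy is
\begin{equation}\label{energy}
E(\Gamma)=\sum_a\sigma_a\int_a\varphi^\circ(\nu)\,ds,
\end{equation}
with $\nu$ the unit normal and $\varphi^\circ$ a smooth elliptic anisotropy. The anisotropic curve shortening flow is the gradient flow of $E$ given by
\begin{equation}\label{flow}
V=m(\nu)\kappa_\varphi\quad\text{on each arc},\qquad
\sum_a\sigma_aD\varphi^\circ(\nu_a)=0\quad\text{at each junction}.
\end{equation}
Here $V$ is the normal velocity, $\kappa_\varphi$ the anisotropic curvature and $m$ a mobility. The second equation is Herring's condition.

For three curves with $\sigma_a=1$ and $m=\varphi^\circ$, Kr\"oner, Novaga and Pozzi \cite{KNP} solved \eqref{flow} until a length vanishes or the curvature blows up. G\"o\ss wein, Novaga and Pozzi \cite{GNP} proved that neither happens for data close to a minimizer. For general data singularities cannot be avoided, since arcs and cells disappear. The basic question is therefore whether the flow can be continued for all times \emph{as a flow of networks}.

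Even in the isotropic case only partial answers are available. Classical solutions can be restarted after certain singularities \cite{INS}, but the resulting theory rests on assumptions about blow-up limits and about the accumulation of singular times \cite{MNPS}. For equal tensions, Kim and Tonegawa \cite{KT1} and Stuvard and Tonegawa \cite{ST} constructed global flows in the sense of Brakke \cite{Br}. By \cite{KT2}, at almost every time such a planar flow consists locally of finitely many $W^{2,2}$ curves meeting at angles of $0$, $60$ or $120$ degrees. These curves may have higher multiplicity, in which case the energy is not that of the partition and the visible interfaces need not satisfy Herring's condition. The same difficulty makes the existence theorems for BV solutions in \cite{LS,LO,LSi} conditional; see the overview in \cite{FHLS}. In \cite{ST} multiplicity one is obtained for a short time under a density bound. The recent unconditional convergence theorems \cite{LT,DS} also produce Brakke flows. For anisotropic energies there are minimizing movements of partitions \cite{BCK}, and results for two phases under a non-fattening assumption \cite{ADMS}.

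Our main result, Theorem \ref{main}, answers the question for every anisotropy and all tensions satisfying the strict triangle inequality. Every embedded initial network has a global evolution with the following properties.
\begin{itemize}
\item At almost every time it is a finite embedded network of multiplicity one, whose arcs meet at positive angles and satisfy Herring's condition. The number of cells does not increase.
\item At these times it is a smooth solution of \eqref{flow} in a space-time neighborhood of each arc and each triple junction. For equal tensions, any other junction is a crossing of two curves.
\item Across the exceptional times the phases move continuously with velocity $V$, and Brakke's inequality holds.
\end{itemize}
In particular the evolution is a BV solution. To our knowledge this is new, for three or more phases, even in the isotropic case with equal tensions. We do not show that the exceptional times are finite in number, nor that crossings occur only at a null set of times. We neither assume nor prove anything about blow-up limits at exceptional times.

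There is no comparison principle for partitions, and we have no monotonicity formula for anisotropic networks. The proof uses planar topology instead. We work in the closure of the class of networks with at most $n$ cells. A sheeting theorem shows that, at almost every time, two curves of the flow which touch must coincide. It follows that multiplicity can occur only where an entire cell has collapsed. This cell can then be discarded, which happens fewer than $n$ times.

Alternating between energy reduction and motion is the idea of \cite{Br,KT1}; we organize it as in Nagumo's viability theorem \cite{Na}. The regularity theory follows the blow-up method of \cite{Br,KaT,TW}, with an induction on the number of sheets in the spirit of \cite{Wi}. At triple junctions we use the parametrization of \cite{DG,GNP}.

The paper is organized as follows. Section \ref{prelim} fixes the notation and the notion of solution. Section \ref{weak} introduces the class of weak networks and studies its almost minimizers. These are used in Section \ref{construction} to construct a flow which may have multiplicity. The sheeting theorem is proved in Section \ref{sheets}. In Section \ref{global} we remove the multiplicity, treat triple junctions and prove Theorem \ref{main}.

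\section{Preliminaries}\label{prelim}
\subsection{Notation}
Let $\Omega\subset\R^2$ be bounded, open and strictly convex with $C^1$ boundary. The anisotropy $\varphi^\circ$ is a norm, smooth away from $0$, whose square is uniformly convex. The mobility $m:S^1\to(0,\infty)$ is smooth and even. There are finitely many phases, and
\begin{equation}\label{triangle}
\sigma_{ii}=0,\qquad \sigma_{ij}=\sigma_{ji},\qquad \sigma_{ik}<\sigma_{ij}+\sigma_{jk}\quad\text{whenever }j\notin\{i,k\}.
\end{equation}
We write $\perp$ for the anticlockwise rotation by $90$ degrees and set
\[
\|v\|=\varphi^\circ(v^\perp),\qquad N(v)=D\|\cdot\|(v).
\]
On a curve with unit tangent $\tau$, normal $\nu=\tau^\perp$ and curvature $\kappa$ we write $N=N(\tau)$. Then $N^\perp=D\varphi^\circ(\nu)$, $N\cdot\tau=\|\tau\|$ and
\[
\partial_sN=\kappa_\varphi\nu,\qquad \kappa_\varphi=(D^2\varphi^\circ(\nu)\tau\cdot\tau)\kappa.
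\]
From now on $V$ is an abbreviation for $m(\nu)\kappa_\varphi$.

The map $N$ is an odd, orientation preserving diffeomorphism from $S^1$ onto the unit circle of the dual norm $\|\cdot\|_*$, which is strictly convex. For a unit vector $e$ let $w=N(e)^\perp/\|e\|$. Ellipticity gives, for all unit vectors $\tau$,
\begin{gather}
\|\tau\|-N(e)\cdot\tau\ge c|\tau-e|^2,\label{ell1}\\
(N(\tau)\cdot w)(\tau\cdot e^\perp)\ge c(\tau\cdot e^\perp)^2,\qquad |N(\tau)\cdot w|\le C|\tau\cdot e^\perp|.\label{ell2}
\end{gather}
The \emph{coordinates adapted to $e$} are defined by $x=\xi e+zw$. Thus $\xi=N(e)\cdot x/\|e\|$ and $z=e^\perp\cdot x$. The projection $x\mapsto\xi e$ does not increase $\|\cdot\|$, and along any curve
\begin{equation}\label{ell3}
|N^\perp\cdot\nabla\xi|=|N\cdot w|\le C|\partial_sz|.
\end{equation}
On a graph $z=u(\xi)$ we have $\|\tau\|ds=f(u')d\xi$, where $f(p)=\|e+pw\|$ satisfies $f'(0)=0$ and $f''>0$. Moreover $\kappa_\varphi=f''(u')u''$ and $V\,ds=(A(u'))'d\xi$ for a smooth function $A$ with $A'>0$. So the flow of graphs is
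\begin{equation}\label{graph}
\partial_tu=(A(u'))'.
\end{equation}
We only use small slopes, and modify $A$ outside $[-1,1]$ so that $c\le A'\le C$.

\subsection{The geometric flow}
\begin{defi}[Networks]
A \emph{network} is a finite union $\Gamma\subset\overline\Omega$ of simple regular $C^1$ arcs, possibly closed, which meet each other and $\partial\Omega$ only at endpoints and are not tangent to $\partial\Omega$. Each \emph{cell}, that is each component of $\Omega\setminus\Gamma$, carries a phase, and the two sides of an arc carry different phases. We call $\Gamma$ a \emph{Herring network} if its arcs are of class $W^{2,2}$ and, at each endpoint in $\Omega$, the outgoing tangents $\tau_a$ are pairwise distinct and satisfy
\begin{equation}\label{balance}
\sum_a\sigma_aN(\tau_a)=0.
\end{equation}
\end{defi}

Let $\chi_i$ be the characteristic function of phase $i$, and $\chi=(\chi_i)_i$. We write $\int_\Gamma h\,\sigma ds=\sum_a\sigma_a\int_ah\,ds$ and define
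\begin{gather*}
\mu_\Gamma(\psi)=\int_\Gamma\psi\|\tau\|\,\sigma ds,\qquad
\cA_i(\Gamma,\psi)=-\int_\Omega\psi\,V\nu\cdot dD\chi_i,\\
\cB(\Gamma,\psi)=\int_\Gamma\big(VN^\perp\cdot\nabla\psi-\psi V\kappa_\varphi\big)\,\sigma ds.
\end{gather*}
We fix an initial network $\Gamma_0$ and put $P=\Gamma_0\cap\partial\Omega$, which may be empty. The set $K=\conv\Gamma_0$ lies in $\Omega\cup P$, and its tangent cone at a point of $P$ contains no line.

\begin{defi}[Global flow]\label{defflow}
A \emph{global flow} starting at $\Gamma_0$ is a family of partitions $\chi(t)$, $t\ge0$, with $\chi(0)=\chi(\Gamma_0)$ and the following properties. For $t$ in a set $\cG\subset(0,\infty)$ of full measure, $\chi(t)$ is the partition of a Herring network $\Gamma(t)\subset K$ with the same phases along $\partial\Omega$ as $\Gamma_0$. We have $\int_0^\infty\int_{\Gamma(t)}\kappa^2\,ds\,dt<\infty$. With $\mu_t=\mu_{\Gamma(t)}$ and $\mu_0=\mu_{\Gamma_0}$, all nonnegative $\psi\in C^2(\R^2)$ satisfy
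\begin{align}
\int_\Omega\psi\,(\chi_i(t_2)-\chi_i(t_1))\,dx&=\int_{t_1}^{t_2}\cA_i(\Gamma(t),\psi)\,dt&&\text{for all }0\le t_1<t_2,\label{T}\\
\mu_{t_2}(\psi)-\mu_{t_1}(\psi)&\le\int_{t_1}^{t_2}\cB(\Gamma(t),\psi)\,dt&&\text{for }t_1<t_2\text{ in }\cG\cup\{0\}.\label{B}
\end{align}
\end{defi}

\begin{rem}[Meaning of the conditions]
Equation \eqref{T} says that the interfaces move with velocity $V$. It implies that $\chi$ is $\frac12$-H\"older continuous in time with values in $L^1$, so no cell can vanish suddenly. Inequality \eqref{B} is Brakke's inequality, and $\psi=1$ gives the energy dissipation inequality. Smooth solutions of \eqref{flow} satisfy both with equality. Note that $\mu_t$ counts every arc exactly once.
\end{rem}

\section{Weak networks and almost minimizers}\label{weak}
\subsection{A compact class of networks}
A \emph{labelled graph} is a finite graph $G$, with loops and multiple edges allowed, which has the points of $P$ among its vertices and no other isolated vertex. Each edge is oriented and carries two different phases, a left and a right one. An \emph{$n$-embedding} is an injective piecewise linear map $G\to\Omega\cup P$ fixing $P$ whose image has at most $n$ cells. We require that these cells carry phases matching the labels of the edges and the phases of $\Gamma_0$ along $\partial\Omega$.

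\begin{defi}[Weak networks]
The class $\cN_n$ consists of all Lipschitz maps $F:G\to K$, on any labelled graph, which are uniform limits of $n$-embeddings.
\end{defi}

A network in $K$ with at most $n$ cells and the right boundary phases belongs to $\cN_n$. We parametrize edges with constant speed. We suppress vertices of degree two outside $P$, keeping one on each closed curve. No vertex outside $P$ has degree one, so by Euler's formula only finitely many labelled graphs occur. Constants may depend on $n$.

We define $E(F)$ and $\mu_F$ by summing over the edges, so that overlapping edges are counted repeatedly. For an embedding, $\chi_i$ is the winding number of the cycle formed by the edges and boundary arcs adjacent to phase $i$. We define $\chi_i(F)$ in the same way. Winding numbers converge off the null set $F(G)$, so $\chi(F)$ is a partition. The Arzel\`a--Ascoli theorem and the lower semicontinuity of length give the following.

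\begin{lemma}[Compactness]\label{compact}
A sequence in $\cN_n$ with bounded energy has a subsequence $F_k$, defined on a single graph, which converges uniformly to some $F\in\cN_n$. Moreover $\chi(F_k)\to\chi(F)$ in $L^1$, and $\mu_F(\psi)\le\liminf\mu_{F_k}(\psi)$ for continuous $\psi\ge0$.
\end{lemma}

A \emph{cluster} of $F$ is a component of the union of all vertices and all edges on which $F$ is constant. It is \emph{pinned} if it contains a vertex from $P$, and \emph{free} otherwise. Its \emph{arms} are the ends of nonconstant edges attached to it. A \emph{junction} is a free cluster with at least three arms. When convenient, an interior point of a nonconstant edge is regarded as a free cluster with two arms.

We call $F$ \emph{balanced} if its nonconstant edges are of class $W^{2,2}$ and \eqref{balance} holds at every free cluster. The arms of a free cluster with two arms then join to a $W^{2,2}$ curve with constant labels. By \eqref{ell2}, tangents satisfying \eqref{balance} lie in no open half-plane, and they lie in a closed one only if they are collinear.

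For balanced $F$ the quantities $\cA_i(F,\psi)$ and $\cB(F,\psi)$ are defined as before. Two $W^{2,2}$ curves have the same tangent and curvature almost everywhere on their intersection. Hence $V\nu$ is a function in $L^2(\mu_F)$, and $\cA_i$ and $\cB$ depend only on $\mu_F$ and $\chi(F)$.

\begin{lemma}[Approximation]\label{tame}
Let the nonconstant edges of $F\in\cN_n$ be regular $C^1$ curves.
\begin{itemize}
\item[i.)] If two disjoint paths in $G$ are mapped to graphs $u,v$ over the same interval, then $u\le v$ or $v\le u$.
\item[ii.)] Consider finitely many disjoint circles which are transversal to $F$ and avoid the images of the vertices. The approximating embeddings can be chosen to cross these circles exactly once for each crossing of $F$.
\end{itemize}
\end{lemma}
\begin{proof}
If $u-v$ changed sign, any two nearby paths would intersect. For ii.) take a tiny disc around each crossing point. An approximating embedding meets it in disjoint arcs, and we replace each arc by its chord. The chords are disjoint, and each passage of $F$ gives exactly one chord which meets the circle. Then let the discs shrink.
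\end{proof}

\subsection{Regularity of almost minimizers}
Let $\cT$ be the set of $\psi\in C^2(\R^2)$ with $0\le\psi\le1$ and $|\nabla\psi|,|D^2\psi|\le1$. We measure the error made in jumping from $F$ to $\tilde F$ by
\[
d(F,\tilde F)=\sup_{\psi\in\cT}\big(\mu_{\tilde F}(\psi)-\mu_F(\psi)\big)+\sum_i\sup_{\psi\in\cT}\Big|\int_\Omega\psi\,(\chi_i(\tilde F)-\chi_i(F))\,dx\Big|.
\]
This is nonnegative and satisfies the triangle inequality. It is not symmetric, because a loss of energy is not penalized.

\begin{defi}[Minimal networks]
Let $\Lambda\ge1$. We call $F\in\cN_n$ \emph{$\Lambda$-minimal} if $E(F)\le E(\tilde F)+\Lambda d(F,\tilde F)$ for all $\tilde F\in\cN_n$.
\end{defi}

Given $F\in\cN_n$, the function $E+\Lambda d(F,\cdot)$ has a minimizer $F^*$ by Lemma \ref{compact}. By the triangle inequality,
\begin{equation}\label{relax}
F^*\text{ is $\Lambda$-minimal}\qquad\text{and}\qquad E(F^*)+\Lambda d(F,F^*)\le E(F).
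\end{equation}
The next result corresponds to the Steiner property of minimizing clusters, see \cite{FPS}. The new point is that competitors must not create cells.

\begin{prop}[Structure of minimal networks]\label{minimal}
A $\Lambda$-minimal $F$ is balanced. The arms of a junction meet at angles at least $\omega_0>0$, where $\omega_0$ depends only on $\varphi^\circ$ and the tensions. If all tensions are equal, every junction has three arms.
\end{prop}
\begin{proof}
Let $\mu=\mu_F$. In Steps 1 to 3 constants may depend on $F$ and $\Lambda$. If $\tilde F\in\cN_n$ has the same measure and phases as $F$ outside a disc $B_r$, then
\begin{equation}\label{local}
E(F)-E(\tilde F)\le Cr\,(r+\mu(B_r)).
\end{equation}
Indeed, we may assume $E(\tilde F)\le E(F)$, and test functions oscillate by at most $2r$ in $B_r$.

\emph{Step 1: Decay of the mass.} Let $x_0\in K$ and suppose that $B_{2r}(x_0)$ contains no point of $P\setminus\{x_0\}$. Compose $F$ with the radial homeomorphism which contracts $B_r(x_0)$ by the factor $\frac12$, is the identity outside $B_{2r}(x_0)$, and is affine along rays in between. By convexity of $K$ and $\Omega$ the result lies in $\cN_n$. For small $r$, \eqref{local} gives
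\[
\mu(B_r)\le C\mu(B_{2r}\setminus B_r)+Cr^2.
\]
We add $C\mu(B_r)$ to both sides and iterate, first for centers in $P$ and then for the others. This yields $\mu(B_r(x))\le Cr^\beta$ for all $x$ and $r$, with some $\beta\in(0,1)$.

\emph{Step 2: Regularity of the edges.} Let $\alpha$ be a subarc of an edge, with small diameter $\varrho$. Let $h$ be its maximal distance from the segment joining its endpoints. We claim that
\begin{equation}\label{flatarc}
h\le C\varrho\,\big(\varrho+\mu(\conv\alpha)\big).
\end{equation}
We may assume that $h>0$ and that $\alpha$ contains no vertex. There is an open half-plane $H$, with boundary $L$, whose closure misses the endpoints of $\alpha$ and which contains a point $x\in\alpha$ at distance $h/2$ from $L$. We use adapted coordinates with $H=\{z>0\}$.

Let $F_k\to F$ be $n$-embeddings in general position with respect to $L$. The part of $F_k$ corresponding to $\alpha$ contains an arc $\gamma_k=F_k(I_k)$ which passes near $x$ and lies in $H$, apart from its endpoints on $L$. Let $S_k$ be the segment between these endpoints, and let $D_k$ be the closed region bounded by $\gamma_k\cup S_k$. Let $\pi_k$ be the projection onto $L$ along $w$, followed by the nearest point projection from $L$ to $S_k$. It does not increase $\|\cdot\|$-distances. Define $\tilde F_k$ as the affine parametrization of $S_k$ on $I_k$, as $\pi_k\circ F_k$ on the rest of $F_k^{-1}(D_k)$, and as $F_k$ elsewhere.

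The map $\tilde F_k$ is a uniform limit of $n$-embeddings. To see this, let $T_\eta(\xi,z)=(c_\eta(\xi),\eta z)$, where $c_\eta$ is continuous, is the identity on $S_k$ and has slope $\eta$ elsewhere. Apply $T_\eta$ to the part of $F_k$ in $D_k$. This part is attached to the rest only along $S_k$. Its image lies within $O(\eta)$ of $S_k$, whereas the part of $F_k$ in $\overline H\setminus D_k$ has positive distance from $S_k$. So for small $\eta$ we obtain an embedding with the same number of cells. For the same reason we may then replace $T_\eta(\gamma_k)$ by an arc in $H$ which encloses it and is $O(\eta)$-close to the affine parametrization of $S_k$. Now let $\eta\to0$.

The maps $\tilde F_k$ are equicontinuous. Along a subsequence, $\tilde F_k$, $I_k$, $\gamma_k$, $S_k$, $\pi_k$ converge to $\tilde F$, $I$, $\gamma$, $S$, $\pi$. On intervals outside $I$ the $\|\cdot\|$-length of $\tilde F$ is at most that of $F$. Since also $S\subset K$, we have $\tilde F\in\cN_n$. Let $h_1\ge h/2$ be the maximal distance of $\gamma$ from $S$. Comparing $\gamma$ with the two segments through a farthest point and using \eqref{ell1}, we get
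\[
E(F)-E(\tilde F)\ge c\,h_1^2/\varrho.
\]
Only points of $\conv\gamma$ are moved. This set has area at most $Ch_1\varrho$, and $\pi$ moves its points by at most $Ch_1$. As $\pi(\gamma)$ covers $S$, it follows that $d(F,\tilde F)\le Ch_1(\varrho+\mu(\conv\gamma))$. Minimality gives \eqref{flatarc}.

By Step 1 and Lemma \ref{holder}, nonconstant edges are regular $C^{1,\beta}$ curves. Therefore $\mu(B_r)\le Cr$, and a second application of \eqref{flatarc} shows that they are $C^{1,1}$.

\emph{Step 3: Balance.} Let $p\in K$ and let $r$ be small. Then $F^{-1}(\overline B_r(p))$ consists of the clusters at $p$ and initial parts of their arms, which exit at points $p+r\tau_a+o(r)$. Choose embeddings as in Lemma \ref{tame}. The exit points of different clusters do not interlace on the boundary of the strictly convex set $B_r(p)\cap\Omega$, where $p$ counts as an exit point of a pinned cluster. Hence their convex hulls are disjoint.

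We may thus replace each free cluster by straight segments from its exit points to any center in the relative interior of their convex hull. A pinned cluster is replaced by the segments to $p$, and free clusters without arms are deleted. The same boundary arcs are connected within the disc before and after this operation. So the phases remain consistent and the number of cells does not increase. Passing to the limit, dividing \eqref{local} by $r$ and letting $r\to0$, we find
\[
\sum_Z\Phi_Z(0)\le\sum_Z\min\{\Phi_Z(q):q\in\conv\{\tau_a\}_{a\text{ arm of }Z}\},\qquad \Phi_Z(q)=\sum_{a\text{ arm of }Z}\sigma_a\|\tau_a-q\|,
\]
where $Z$ runs through the free clusters at $p$. By \eqref{ell2}, $\Phi_Z$ has no critical point outside this convex hull. So each minimum is a global one, and it is attained at $0$. This is \eqref{balance}.

\emph{Step 4: Angles.} We may assume that the cyclic order of the exit points is the same for all approximating embeddings. Consider two consecutive arms of a junction which enclose an angle $\omega\in[0,\pi)$. Let $i$ be the phase between them and let $j,l$ be the phases on their other sides.

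In the competitor of Step 3 take all centers at $p+o(r)$. Detach the two segments from their center and let them meet at a point of the triangle spanned by the center and their exit points. Join this point to the center by a new edge if $j\ne l$. No cell is created. Letting first $r\to0$ and then the new point tend to the center, we obtain
\begin{equation}\label{zip}
\big(\sigma_{ji}N(\tau_1)+\sigma_{il}N(\tau_2)\big)\cdot v\le\sigma_{jl}\|v\|\qquad\text{for all $v$ in the sector between $\tau_1$ and $\tau_2$}.
\end{equation}
With $v=\tau_1$, \eqref{triangle} gives $\omega\ge\omega_0$. An angle $\omega\ge\pi$ cannot occur, since by balance all arms would be collinear and another angle would vanish.

Finally let all tensions be equal. As $N(\tau_1)+N(\tau_2)$ is a positive multiple of $N(v)$ for some $v$ in the sector, \eqref{zip} gives $\|N(\tau_1)+N(\tau_2)\|_*\le1$. The vectors $N(\tau_a)$ are the consecutive sides of a convex polygon. If there were at least four, then four consecutive vertices would form a convex quadrilateral with two opposite sides of dual length $1$ and diagonals of dual length at most $1$. This contradicts the strict triangle inequality at the intersection of the diagonals.
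\end{proof}

\subsection{Limits with bounded curvature}
\begin{lemma}[Steep paths]\label{steep}
For $\delta>0$ there is $c(\delta)>0$ with the following property. Let $F\in\cN_n$ be balanced, let $z=e^\perp\cdot x$, and let $|\partial_sz|\ge\delta$ at some point of a nonconstant edge. Then there is a path in $G$ from this point along which $\partial_sz\ge c(\delta)$, and which ends at a pinned cluster or has $\int|\kappa|\,ds\ge c(\delta)$.
\end{lemma}
\begin{proof}
Let $j=\sigma_aN(\tau)\cdot w$, with $\tau$ the direction of travel. By \eqref{ell2} we can start with $j\ge c\delta$. Along an edge, $j$ changes by at most $C\int|\kappa|\,ds$. Let $M$ be twice the maximal number of edges. If we reach a free cluster with $j>0$, then by \eqref{balance} we can leave it with a value at least $j/M$. While $j>0$, the coordinate $z$ increases strictly, so at most $M$ clusters are passed. Hence $j\ge c\delta M^{-M}-C\int|\kappa|\,ds$ along the path.
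\end{proof}

\begin{lemma}[Admissible networks]\label{admissible}
Let $F_k$ be $\Lambda_k$-minimal networks on one graph, with bounded energy and bounded $\int\kappa^2ds$, and let $F_k\to F$ uniformly. We call such a limit \emph{admissible}. Then $F$ is balanced, $\mu_{F_k}\to\mu_F$, and for $\psi\ge0$
\[
\cA_i(F_k,\psi)\to\cA_i(F,\psi),\qquad\limsup\cB(F_k,\psi)\le\cB(F,\psi).
\]
Moreover, for each unit vector $e$, each junction of $F$ has an arm with $|\tau_a\cdot e^\perp|\ge\delta_*$. The constant $\delta_*>0$ does not depend on the sequence.
\end{lemma}
\begin{proof}
An edge which is nonconstant in the limit converges in $C^1$ and weakly in $W^{2,2}$. On the other edges the length and $\int|\kappa|\,ds$ tend to zero. This gives the convergence statements. Summing \eqref{balance} over the clusters of $F_k$ contained in a cluster of $F$ shows that $F$ is balanced.

A junction $Z$ of $F$ contains a junction of $F_k$. By Proposition \ref{minimal}, the latter has an arm with $|\partial_sz|\ge\sin(\omega_0/2)$. For large $k$ the path of Lemma \ref{steep} cannot end within $Z$, so it enters an arm of $Z$. We take $\delta_*=c(\sin(\omega_0/2))$.
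\end{proof}

\section{Construction of a generalized flow}\label{construction}
For balanced $F$, a time step $h\ge0$ and $\tilde F\in\cN_n$ let
\begin{align*}
\Delta(F,h,\tilde F)={}&\sup_{\psi\in\cT}\big(\mu_{\tilde F}(\psi)-\mu_F(\psi)-h\cB(F,\psi)\big)\\
&+\sum_i\sup_{\psi\in\cT}\Big|\int_\Omega\psi\,(\chi_i(\tilde F)-\chi_i(F))\,dx-h\cA_i(F,\psi)\Big|.
\end{align*}
For $h=0$ this equals $d(F,\tilde F)$, and $F$ need not be balanced. Taking $\psi=1$ shows $E(\tilde F)\le E(F)+\Delta$.

\begin{lemma}[One time step]\label{step}
Let $F\in\cN_n$ be balanced and $\eta>0$. For all small $h>0$ there is $\tilde F\in\cN_n$ with $\Delta(F,h,\tilde F)\le\eta h$.
\end{lemma}
\begin{proof}
Let $\mathcal X$ be the cone of finite sums $X(x)=\sum_j\zeta_j(x)(q_j-x)$ with $q_j\in K$ and $0\le\zeta_j\in C_c^\infty(\Omega)$. For small $h$, the map $\mathrm{id}+hX$ is a diffeomorphism of $\Omega$ which maps $K$ into $K$. So $\tilde F=(\mathrm{id}+hX)\circ F\in\cN_n$. Integrating by parts and using \eqref{balance}, we have, uniformly for $\psi\in\cT$,
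\begin{align*}
\mu_{\tilde F}(\psi)-\mu_F(\psi)&=h\int_F\big(\|\tau\|\nabla\psi-(\partial_s\psi)N-\psi\kappa_\varphi\nu\big)\cdot X\,\sigma ds+O(h^2),\\
\int_\Omega\psi\,(\chi_i(\tilde F)-\chi_i(F))\,dx&=-h\int_\Omega\psi X\cdot dD\chi_i(F)+O(h^2).
\end{align*}
The coefficients of $h$ are continuous in $X\in L^2(\mu_F)$, uniformly in $\psi$. For $X=V\nu$ they equal $\cB$ and $\cA_i$. It remains to show that $V\nu$ lies in the closure of $\mathcal X$.

Let $Y\in L^2(\mu_F)$ satisfy $\int Y\cdot X\,d\mu_F\le0$ for all $X\in\mathcal X$. Then for $\mu_F$-almost every $x$ the function $q\mapsto Y(x)\cdot q$ attains its maximum over $K$ at $x$. Since the edges lie in $K$, this gives $Y\cdot\kappa\nu\le0$ almost everywhere. Hence $\int Y\cdot V\nu\,d\mu_F\le0$, and the Hahn--Banach theorem concludes the proof.
\end{proof}

\begin{prop}[Generalized flows]\label{genflow}
For $F_0\in\cN_n$ there are partitions $\chi(t)$ and measures $\mu_t$, $t\ge0$, with $\chi(0)=\chi(F_0)$ and $\mu_0=\mu_{F_0}$, such that:
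\begin{itemize}
\item[i.)] For every $t$ there is $F_t\in\cN_n$ with $\chi(F_t)=\chi(t)$ and $\mu_{F_t}\le\mu_t$. For almost every $t$ it is admissible and $\mu_{F_t}=\mu_t$.
\item[ii.)] \eqref{T} and \eqref{B} hold for all $0\le t_1<t_2$, with $F_t$ in place of $\Gamma(t)$.
\end{itemize}
\end{prop}
\begin{proof}
\emph{Step 1: Approximate flows.} Fix $\Lambda\ge1$ and put $T=\sqrt\Lambda$. A \emph{chain} consists of $F^0=F_0,F^1,\dots,F^l\in\cN_n$ and steps $h_0,\dots,h_{l-1}\in[0,1/\Lambda]$. We require that its duration $\sum h_j$ is at most $T+1$, and that $F^j$ is $\Lambda$-minimal whenever $h_j>0$. Consider a minimizing sequence of chains for
\[
\mathcal J=E(F^l)+\Lambda\sum_j\Delta(F^j,h_j,F^{j+1})-\sum_jh_j.
\]
We claim that the durations eventually exceed $T$. Otherwise take a subsequence with durations at most $T$ whose last elements converge to some $F$. By Lemma \ref{compact} and the precompactness of $\cT$ in $C(K)$, appending $F$ with step $0$ increases $\mathcal J$ by at most $o(1)$. Appending $F^*$ from \eqref{relax} with step $0$ does not increase it. Now Lemma \ref{step}, with $\eta=1/(2\Lambda+2)$, provides a further step of a fixed size $h>0$ which lowers $\mathcal J$ by at least $h/2$. This is a contradiction.

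The trivial chain has $\mathcal J=E(F_0)$. So there is a chain of duration at least $T$ with
\[
\sum_j\Delta(F^j,h_j,F^{j+1})\le(E(F_0)+T+2)/\Lambda.
\]
Let $F_\Lambda(t)=F^j$ on the $j$-th time interval. Then $F_\Lambda$ satisfies \eqref{T} and \eqref{B} between grid times, up to errors which tend to zero as $\Lambda\to\infty$. In particular its energy is bounded, and so is $\int_0^Ty_\Lambda\,dt$, where $y_\Lambda(t)=\int_{F_\Lambda(t)}\kappa^2ds$.

\emph{Step 2: The limit.} For $\psi\in\cT$ we have $|\nabla\psi|^2\le C\psi$, hence $\cB(F_\Lambda,\psi)\le C$. Also $|\cA_i(F_\Lambda,\psi)|\le C\sqrt{y_\Lambda}$. Thus $\mu_{F_\Lambda(t)}(\psi)-Ct$ is nonincreasing and $\int\psi\chi_i(F_\Lambda(t))\,dx$ is equicontinuous, up to vanishing errors. By Helly's argument and Lemma \ref{compact}, along a sequence $\Lambda\to\infty$ the measures and partitions converge for every $t$. This defines $\mu_t$ and $\chi(t)$ for $t>0$. By Fatou's lemma $\liminf y_\Lambda(t)<\infty$ for almost every $t$, and i.) follows.

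Fix such a $t$. The convergence statements of Lemma \ref{admissible} hold along every subsequence on which $y_\Lambda(t)$ is bounded, because the limit values depend only on $\mu_t$ and $\chi(t)$. The sets $\{y_\Lambda>M\}$ have measure at most $C/M$, so $\cA_i(F_\Lambda(\cdot),\psi)$ converges locally in measure. It is bounded in $L^2$, and \eqref{T} follows.

If $\inf\psi>0$, then $\cB(F_\Lambda(t),\psi)\to-\infty$ whenever $y_\Lambda(t)\to\infty$. Hence $\limsup\cB(F_\Lambda(t),\psi)\le\cB(F_t,\psi)$, and Fatou's lemma gives \eqref{B}. In particular $\int_0^\infty\int_{F_t}\kappa^2ds\,dt<\infty$. For general $\psi\ge0$ we apply this to $\psi+\eta$ and let $\eta\to0$.
\end{proof}

\section{Regularity near multiple lines}\label{sheets}
Fix a generalized flow as in Proposition \ref{genflow}. By \eqref{B} we have $\mu_{t+}\le\mu_t\le\mu_{t-}$, so $\mu_t$ is continuous outside a countable set. We call $t>0$ \emph{ordinary} if it is a continuity time at which $F_t$ is admissible and $\mu_{F_t}=\mu_t$. Statements about time slices in this section refer to ordinary times.

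By \eqref{B} there is a finite measure $\cD\ge V\kappa_\varphi\,\sigma ds\,dt$ on $\R^2\times(0,\infty)$, the \emph{dissipation}, such that for all $C^1$ functions $\psi(x,t)$
\begin{equation}\label{D}
\mu_t(\psi)\Big|_{t_1}^{t_2}=\int_{t_1}^{t_2}\Big(\mu_t(\partial_t\psi)+\int_{F_t}VN^\perp\cdot\nabla\psi\,\sigma ds\Big)dt-\int_{\R^2\times(t_1,t_2)}\psi\,d\cD.
\end{equation}
Let $0\le\zeta\le1$ be a spatial cutoff and $D=\cD(\spt\zeta\times(t_1,t_2))$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{cont}
|\mu_{t_2}(\zeta^2)-\mu_{t_1}(\zeta^2)|\le D+C\sup|\nabla\zeta|\Big((t_2-t_1)\,D\sup_{[t_1,t_2]}\mu_t(\zeta^2)\Big)^{1/2}.
\end{equation}

Let $C_r=C_r(x,t)=B_r(x)\times(t-r^2,t+r^2)$, with $B_r(x)\cap P=\emptyset$. A \emph{piece} of the flow in $C_r$ is its restriction to a relatively open and closed subset of $\spt(\mu_t\,dt)\cap C_r$. A piece satisfies \eqref{D} for test functions with compact spatial support in $B_r$. For a piece we keep the notation $\mu_t$, $\cD$, and write $y(t)=\int\kappa^2ds$. All properties used below are invariant under parabolic rescaling.

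\begin{lemma}[Clearing out]\label{clear}
There is $c_0>0$ such that a piece in $C_r$ with $\int\mu_t(B_r)\,dt\le c_0r^3$ has no support in $C_{r/2}$.
\end{lemma}
\begin{proof}
For a component of a balanced network with no pinned cluster, and a point $x_0$ on it, we have $\int\|\tau\|\,\sigma ds=-\int\kappa_\varphi\nu\cdot(x-x_0)\,\sigma ds$. If its length $\ell$ is positive, this gives
\begin{equation}\label{closed}
c\le\Big(\int|\kappa|\,ds\Big)^2\le\ell\int\kappa^2ds.
\end{equation}
Let $r=1$ and $r_k=\frac12+2^{-k-1}$. Put
\[
a_k=\int_{|t|<r_k^2}\mu_t(B_{r_k})\,dt,\qquad M_k=\sup_{|t|<r_k^2}\mu_t(B_{r_k})+\cD(C_{r_k}).
\]
Testing \eqref{D} with the square of a cutoff gives $M_{k+1}\le C4^ka_k$. Suppose $M_{k+1}\le c2^{-k}$. Then a component meeting $B_{r_{k+2}}$ stays in $B_{r_{k+1}}$. By \eqref{closed}, the times $|t|<r_{k+2}^2$ at which there is one have measure at most $CM_{k+1}^2$. Hence $a_{k+2}\le CM_{k+1}^3\le C64^ka_k^3$. If $a_0$ is small, induction gives $a_k\le64^{-k}a_0$ for all even $k$.
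\end{proof}

\begin{defi}[Flat pieces]
Consider a piece in $C_r$ and a line $L$ through the center of $B_r$. Let $rh_r$ be the maximal distance of the support from $L$, and let $D_r=\cD(C_r)/r$. The piece is \emph{$(\eps,M)$-flat} if
\[
h_r\le\eps,\qquad D_r\le\eps^2,\qquad\sup_t\mu_t(B_r)\le Mr.
\]
\end{defi}

Consider such a piece in $C_1$, in coordinates adapted to $L$, with $\eps$ small depending on $M$. We call $t$ a \emph{graph time} if $y(t)\le\eps^{1/2}$. The other times have measure at most $C\eps^{3/2}$.

At a graph time, Lemma \ref{steep} shows that $\partial_sz=o(1)$ in $B_{0.9}$ as $\eps\to0$, because a steep path would leave the strip $|z|\le\eps$. By Lemma \ref{admissible} there is no junction in $B_{0.9}$. Over $|\xi|\le0.8$ the piece therefore consists of $W^{2,2}$ graphs, which are ordered by Lemma \ref{tame}.

The sum $\theta$ of their tensions lies in the discrete set $\Theta$ of finite sums of tensions. By \eqref{cont} it is the same at all graph times. We call it the \emph{weight} of the piece. Let $\theta_1,\dots,\theta_J$ be the lengths of the consecutive intervals into which $\Theta$ divides $[0,\theta]$. Repeating graphs where necessary, we can write at all graph times
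\begin{equation}\label{rep}
\mu_t(\psi)=\sum_{j=1}^J\theta_j\int\psi(\xi,u_j)f(u_j')\,d\xi,\qquad u_1\le\dots\le u_J,
\end{equation}
with coefficients which do not depend on $t$.

\begin{lemma}[Height controls dissipation]\label{cacc}
In this situation $D_{1/2}\le\frac18D_1+Ch_1^2$. Moreover $\int_{|\xi|<0.6}(u_j')^2d\xi\le C\eps^2$ at graph times $|t|<\frac12$. The constant depends on $M$.
\end{lemma}
\begin{proof}
Write $h=h_1$ and $D=D_1$. Let $\zeta\in C_c^\infty(B_1)$ equal $1$ on $B_{0.8}$. At every ordinary time, \eqref{balance} gives
\[
\int(N\cdot w)\,\partial_s(\zeta^2z)\,\sigma ds=-\int\zeta^2z\,\kappa_\varphi\,\nu\cdot w\,\sigma ds.
\]
By \eqref{ell2} this implies
\begin{equation}\label{tilt}
\int_{B_{0.8}}(\partial_sz)^2ds\le C\big(h^2+h\sqrt{y(t)}\big).
\end{equation}
Let $\psi=\psi(\xi)\ge0$ equal $1$ for $|\xi|\le0.6$ and $0$ for $|\xi|\ge0.7$. Since $f'(0)=0$, at graph times the quantity $\mu_t(\psi)-\theta f(0)\int\psi\,d\xi$ is comparable to $\sum_j\int\psi(u_j')^2d\xi$.

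Choose a graph time $t_1<-\frac12$ with $y(t_1)\le CD$. For any later graph time $t_2$, we obtain from \eqref{D}, \eqref{ell3} and \eqref{tilt}
\[
c\sum_j\int\psi\,u_j'(\cdot,t_2)^2d\xi+\int_{\R^2\times(t_1,t_2)}\psi\,d\cD\le C(h^2+h\sqrt D)+C\sqrt D\,(h^2+h\sqrt D)^{1/2}.
\]
By Young's inequality the right-hand side is at most $D/16+Ch^2$.
\end{proof}

\begin{teo}[Sheeting]\label{sheeting}
For $M,\delta>0$ there is $\eps>0$ with the following property. For every $(\eps,M)$-flat piece in $C_1$ there are smooth solutions $u_1\le\dots\le u_J$ of \eqref{graph} on $Q=\{|\xi|<\frac13,\ |t|<\frac19\}$, with $|u_j'|\le\delta$, such that \eqref{rep} holds over $Q$ at all ordinary times.
\end{teo}
\begin{proof}
Only finitely many weights are possible for given $M$. We argue by induction on the weight $\theta\in\Theta$, for all $M$ and $\delta$ at once. For $\theta=0$ the claim follows from \eqref{cont} and Lemma \ref{clear}. Let $\theta>0$. We may assume that $M$ is large and $\delta$ is small in terms of $\theta$. Call a point of the support \emph{$\delta$-regular} if near it the piece is a weighted sum of ordered smooth solutions with slopes at most $\delta$ over $L$.

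\emph{Claim.} There are $\rho\in(0,\frac18)$ and $\eps_0>0$ such that the following holds for $\eps\le\eps_0$. Let the origin lie in the support of an $(\eps,M)$-flat piece in $C_1$ of weight $\theta$. Then either the origin is $\delta$-regular, or the piece is $(\eps/2,M)$-flat in $C_\rho$, with weight $\theta$, for a line at angle at most $C\eps$ from $L$.

To prove the claim we consider a sequence of such pieces with $\eps_k\to0$ and converging lines. We show that one of the alternatives holds along a subsequence, with $\rho$ and $C$ independent of the sequence.

\emph{Step 1: The blow-up solves the heat equation.} We work over $|\xi|<\frac12$, $|t|<\frac14$. Test \eqref{D} with $\psi(\xi,z/\eps_k)$. The term containing $\cD$ is $O(\eps_k^2)$, and the remaining integrand is bounded in $L^2(dt)$. So along a subsequence the images of $\mu^k_t$ under $(\xi,z)\mapsto(\xi,z/\eps_k)$ converge, uniformly in $t$, to a continuous family of measures.

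By Lemma \ref{cacc}, the functions $u_j^k/\eps_k$ are bounded in $W^{1,2}$ at graph times. An ordered family of graphs with given coefficients is determined by its measure. Hence there are continuous functions $U_1\le\dots\le U_J$ with $|U_j|\le1$ such that
\begin{equation}\label{unif}
u_j^k(\cdot,t_k)/\eps_k\to U_j(\cdot,t)\quad\text{uniformly, for any graph times }t_k\to t.
\end{equation}
On the set of graph times, $(u_j^k)''/\eps_k$ is bounded in $L^2$, so it converges weakly to $U_j''\in L^2$. The other times contribute $O(\eps_k^{3/4})$ to \eqref{D}. With $b=A'(0)$ we obtain
\begin{equation}\label{kinetic}
\sum_j\theta_j\iint\big(\partial_t\psi(\xi,U_j,t)+b\,\partial_z\psi(\xi,U_j,t)\,U_j''\big)\,d\xi\,dt=0\qquad\text{for all }\psi\in C_c^\infty.
\end{equation}

We show by induction on $J$ that \eqref{kinetic} forces $\partial_tU_j=bU_j''$ for each $j$. Taking $\psi$ linear in $z$, we see that the weighted mean $\bar U$ is a solution. Near a point where $U_1<U_J$, the graphs split into two separated groups, each of which satisfies \eqref{kinetic}. So there all $U_j$ are solutions. Thus $U_j-\bar U$ is a solution wherever it does not vanish, and by Lemma \ref{rado} it is a solution everywhere.

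\emph{Step 2: Convergence of the supports.} Suppose that the points $(\xi_k,z_k/\eps_k,t_k)$ converge to a point on none of the graphs of the $U_j$. Let $x_k$ be the point with coordinates $(\xi_k,z_k)$. By \eqref{unif} there is $\eta>0$ such that $\mu^k_t(B_{2\eta\eps_k}(x_k))=0$ at all graph times in a fixed neighborhood of $t_k$. Every time is within $C\eps_k^{3/2}$ of a graph time. So \eqref{cont} gives
\[
\mu^k_t(B_{\eta\eps_k}(x_k))\le C\eps_k^2\big(1+(\eta\eps_k)^{-2}\eps_k^{3/2}\big)=o(\eps_k)
\]
for all $t$ near $t_k$. By Lemma \ref{clear}, the point $(x_k,t_k)$ is not in the support for large $k$. The supports therefore lie, locally uniformly, within $o(\eps_k)$ of the graphs of $\eps_kU_j$.

\emph{Step 3: The alternatives.} Suppose $U_1(0,0)<U_J(0,0)$. By Step 2, in some fixed cylinder $C_r$ the flow splits into two pieces of weight less than $\theta$. They are $(\eps_k/r,M/r)$-flat. By induction the origin is $\delta$-regular for large $k$.

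Otherwise all $U_j(0,0)$ are equal, and they vanish by Step 2. As the $U_j$ are ordered, they also have a common slope $p$ there. Interior estimates give $|p|\le C$ and $|U_j-p\xi|\le C(\xi^2+|t|)$. Fix a dyadic $\rho$ and measure heights from the line $z=\eps_kp\xi$. For large $k$ and all dyadic $r\in[\rho,\frac18]$ we have $h_r\le Cr\eps_k$ and $\mu_t^k(B_r)\le C\theta r\le Mr$, and the weight is $\theta$. Lemma \ref{cacc} gives
\[
D_{r/2}\le\tfrac18D_r+Cr^2\eps_k^2,\qquad\text{hence}\qquad D_\rho\le C\rho^2\eps_k^2.
\]
The constants do not depend on $\rho$ or on the sequence. Choosing $\rho$ small proves the claim.

\emph{Step 4: The piece consists of graphs at all times.} We apply the claim repeatedly, with $4M$ in place of $M$, around each point of the support in $C_{1/2}$, starting at scale $\frac14$. The lines turn by $O(\eps)$ in total. So for small $\eps$, each such point $(\xi_0,z_0,t_0)$ is $2\delta$-regular, or else the whole support satisfies
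\begin{equation}\label{cone}
|z-z_0|\le C\eps\big(|\xi-\xi_0|+|t-t_0|^{1/2}\big).
\end{equation}
In both cases all tangents at the point have slope at most $2\delta$. Hence there are no junctions at any ordinary time, and the piece consists of ordered graphs. By \eqref{cont} their tensions add up to $\theta$. So \eqref{rep} holds over $Q$ at all ordinary times, with $u_j''\in L^2(Q)$.

If all points of the support over $(\xi_0,t_0)$ are regular, the $u_j$ agree with smooth solutions near $(\xi_0,t_0)$. Otherwise all $u_j$ tend to $z_0$ there, by \eqref{cone}. Thus the $u_j$ extend continuously to $Q$, and they are smooth solutions on the set where $W=u_J-u_1$ is positive.

\emph{Step 5: Conclusion.} By Lemma \ref{rado} we have $\partial_tW=(A(u_J')-A(u_1'))'$ in all of $Q$. This is a linear uniformly parabolic equation for $W\ge0$. By the strong maximum principle there is $t_*\in[-\frac19,\frac19]$ such that $W=0$ for $t<t_*$ and $W>0$ for $t>t_*$. It remains to show that $u=u_1=\dots=u_J$ solves \eqref{graph} for $t<t_*$. Then each $u_j$, being continuous, is a weak solution in $Q$ and hence smooth.

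On a compact rectangle in $\{t<t_*\}$ let $\bar u$ be the solution with the same parabolic boundary values as $u$. For $\eta>0$ let $g=(u-\bar u-\eta)_+$ and $R=A(u')-A(\bar u')$. We test \eqref{D} with $(z-\bar u-\eta)_+^4$. With $f$ and its derivatives evaluated at $u'$, we find in the sense of distributions
\begin{align*}
\frac{d}{dt}\int g^4f\,d\xi&\le\int\Big(4g^3fR'-(4g^3g'f'+g^4f''u'')\,A'(u')u''\Big)d\xi\\
&\le\int\Big(-c\,g^2(g')^2-c\,g^4(u'')^2+C\delta\,g^3|g'||u''|\Big)d\xi\le0.
\end{align*}
Here we integrated the first term by parts and used $|f'|\le C\delta$. We also used that $R$ is $g'$ times a factor in $[c,C]$ where $g>0$. Hence $u\le\bar u$, and symmetrically $u\ge\bar u$. This proves the theorem with $2\delta$ in place of $\delta$.
\end{proof}

\section{Multiplicity one and global existence}\label{global}
\subsection{The flow at almost every time}
We call an ordinary time $t_0$ \emph{good} if $\cD(\R^2\times(t_0-s,t_0+s))=O(s)$ as $s\to0$. Almost every time is good.

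Let $t_0$ be good and rescale the flow parabolically by $1/r$ around a point $(p,t_0)$. On bounded time intervals the rescaled dissipation is $O(r)$. The slice at time $t_0$ converges to the tangent cone of $F_{t_0}$ at $p$, which is a finite union of rays. By \eqref{cont} and Lemma \ref{clear}, the measures and supports converge locally uniformly to this static cone. So for small $r$, Theorem \ref{sheeting} applies near every point of the cone other than its vertex. If the cone is a line, it also applies at the vertex.

\begin{lemma}[No tangential contact]\label{nocusp}
Let $t_0$ be good and $\Gamma=\spt\mu_{t_0}$. Away from $P$ and the images of the junctions, $\Gamma$ is a smooth embedded curve. Near any point $p$, two arms at $p$ either coincide or meet only at $p$. If they have the same tangent, they coincide.
\end{lemma}
\begin{proof}
Let $p\in\Gamma\setminus P$ not be the image of a junction. The curves through $p$ do not cross, so the tangent cone is a line and Theorem \ref{sheeting} applies. By the strong maximum principle, any two of the resulting sheets are identical or disjoint at time $t_0$. This proves the first statement, and the second follows by connectedness.

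Now let the positive $\xi$-axis be a ray of the tangent cone at a point $p$, and let $t_0=0$. Fix $L\ge2$. For small $r$, the flow near this ray consists of ordered smooth solutions over $[r/(2L),r]\times[-r^2,0]$, with $|u_j'|+r|u_j''|=o(1)$. Let $W=u_J-u_1$, and suppose that $W(\xi,0)>0$ for small $\xi>0$. Set
\[
\lambda(r)=\min_{-r^2\le t\le0}W(r,t)/r.
\]
By continuity and the strong maximum principle, $\lambda(r)>0$ for small $r$. Theorem \ref{scalar} iii.), applied after rescaling, gives $\lambda(r/L)\ge c_1\lambda(r)$ for small $r$, with $c_1>0$ independent of $L$. On the other hand, the arms are tangent $W^{2,2}$ curves, so $\lambda(r)\le Cr^{1/2}$. This is a contradiction once $L^{-1/2}<c_1$.
\end{proof}

We call a time $t\ge0$ \emph{reducible} if there is $\hat F\in\cN_{n-1}$ with $\chi(\hat F)=\chi(t)$ and $\mu_{\hat F}\le\mu_t$.

For equal tensions we also need the following notions. Given $N_1$ with $\|N_1\|_*=1$, strict convexity provides a unique pair $\{N_2,N_3\}$ of dual unit vectors with $N_1+N_2+N_3=0$. The \emph{Herring hexagon} $\{\pm N_1,\pm N_2,\pm N_3\}$ is thus determined by any one of its elements. A \emph{cross} is a junction of four arcs whose vectors $N(\tau_a)$ are two opposite pairs in such a hexagon. In the isotropic case it consists of two curves crossing at $60$ degrees.

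\begin{prop}[Multiplicity one]\label{multone}
Let $t_0$ be good and not reducible. Then $\Gamma=\spt\mu_{t_0}$ is a Herring network with exactly $n$ cells, and $\mu_{t_0}=\mu_\Gamma$ and $\chi(t_0)=\chi(\Gamma)$. If all tensions are equal, each junction is a triple junction or a cross.
\end{prop}
\begin{proof}
Let $F=F_{t_0}$. By Lemma \ref{nocusp}, the images of the vertices divide $\Gamma$ into finitely many disjoint open arcs, and $F$ covers each of them a constant number of times.

We first note that if $p$ is the image of a junction $Z$, then all arms at $p$ belong to $Z$. Indeed, $Z$ is balanced and its arms are not collinear, so consecutive arms enclose angles less than $\pi$. By Lemma \ref{tame} ii.), the arms of another cluster at $p$ would lie in one of these closed sectors, which contradicts \eqref{balance}. Likewise, all arms at a point of $P$ belong to the pinned cluster, since the tangent cone of $K$ there contains no line.

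Cover $F(G)$ by small disjoint discs around the images of the vertices, and by thin disjoint strips along the remaining parts of the arcs. Take an $n$-embedding close to $F$ as in Lemma \ref{tame} ii.). In the strip along an arc covered $l$ times, it consists of $l$ disjoint curves from end to end. Between them lie $l-1$ \emph{inner regions}. The embedding divides the boundary of each disc into gaps. We call a gap \emph{short} if it is the end of an inner region, and \emph{long} otherwise.

At a junction or a point of $P$, the single cluster separates all gaps from one another within the disc. In any other disc which meets $\Gamma$, all curves run from one side to the other. There, short gaps are connected only to short gaps, and the two long gaps are separated. It follows that different components of $\Omega\setminus\Gamma$ correspond to different cells of the embedding, and that none of these cells contains an inner region. Nor is any of them enclosed by a cycle in a cluster.

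Suppose that $\Omega\setminus\Gamma$ has fewer than $n$ components. The arcs of $\Gamma$ which separate different phases then form some $\hat F\in\cN_{n-1}$, and $\mu_{\hat F}\le\mu_F$ by \eqref{triangle}. So $t_0$ would be reducible. Hence there are exactly $n$ components. Consequently there is no inner region and no cluster contains a cycle. So every arc is covered once, and by Lemma \ref{nocusp} the tangents at a junction are distinct. This proves the first statement.

Let the tensions be equal, and let $F_k\to F$ be minimal networks as in Lemma \ref{admissible}. In $F_k$, a junction of $F$ appears as a planar tree of triple junctions. On the edges joining them $\int|\kappa|\,ds\to0$. So all vectors $N(\tau_a)$ at the junction of $F$ lie in one Herring hexagon. They are distinct and add up to zero. Hence they form an alternating triple, two opposite pairs, or the whole hexagon. Some triple junction of the tree carries two consecutive arms, and their vectors are not adjacent in the hexagon. This excludes the whole hexagon.
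\end{proof}

\subsection{Smoothness at triple junctions}
\begin{prop}[Smoothness]\label{smooth}
Let $t_0$ be a good time in an open interval without reducible times. Let $p$ be an interior point of an arc of $\Gamma(t_0)=\spt\mu_{t_0}$, a triple junction, or a point of $P$ at which exactly one arc ends. Then near $(p,t_0)$ the flow is a solution of \eqref{flow} which is smooth up to the junction or endpoint.
\end{prop}
\begin{proof}
At an interior point of an arc between the phases $i$ and $j$ we apply Theorem \ref{sheeting}. At nearby times the sheets have total tension $\sigma_{ij}$, and by continuity of $\chi$ they lead from phase $i$ to phase $j$. By \eqref{triangle} there is only one sheet. We now treat a triple junction.

\emph{Step 1: The topology is constant.} At good times $t$ near $t_0$, the network $\Gamma(t)$ is a triod near $p$. Indeed, outside an arbitrarily small disc around $p$ it consists of three smooth arcs when $t$ is close to $t_0$. They separate three different phases, so they are joined inside the disc. If they do not form a triod, the disc contains a cell. Replacing the part in the disc by a straight triod gives an element of $\cN_{n-1}$. If this happened for a sequence $t\to t_0$, then $t_0$ would be reducible by Lemma \ref{compact}. We denote the junction of $\Gamma(t)$ by $p(t)$.

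\emph{Step 2: Decay of the dissipation.} Call $C_r(x,t)$ an \emph{$\eps$-cylinder} if $\cD(C_r)\le\eps^2r$ and there is a good time $s$ with $|s-t|<r^2$ and $p(s)=x$, at which $\Gamma(s)\cap B_r$ is connected and has $\int\kappa^2ds\le\eps^2/r$. We claim that for suitable $\rho$ and all small $\eps$ there is then a $\rho^{7/8}\eps$-cylinder $C_{\rho r}(\tilde x,t)$ with $|\tilde x-x|\le C\eps r$.

Normalize to $C_1(0,0)$ and consider a sequence with $\eps\to0$. Let $Y$ be the tangent cone of $\Gamma(s)$ at the origin, with normals $\nu_a$. As at the beginning of this section, away from the vertex the flow consists of three smooth graphs $u_a$ over the rays of $Y$. By \eqref{T}, in $B_{0.9}$ the phases differ from those of $Y$ by $O(\eps)$ in $L^1$. So $u_a$ and its derivatives are $O(\eps)$ away from the vertex. Along a subsequence, $u_a/\eps$ converges there smoothly to a solution of $\partial_tU_a=m(\nu_a)f_a''(0)U_a''$.

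At a time when $y(t)$ is small, the three arcs are $C\sqrt{y(t)}$-close to straight rays. The $L^1$ bound then shows that they are graphs up to the junction, and that
\begin{equation}\label{uptovertex}
|p(t)|+\sum_a\|u_a(\cdot,t)\|_{W^{2,2}}\le C\big(\eps+\sqrt{y(t)}\big).
\end{equation}
So $U_a$ is bounded in $L^2_tW^{2,2}_\xi$ up to $\xi=0$. At times with $y=O(\eps^2)$ the convergence holds in $C^1$ up to the junction. Linearizing the concurrency of the arcs and \eqref{balance}, we get for almost every $t$
\begin{equation}\label{linbc}
U_a(0,t)=q(t)\cdot\nu_a\ \text{ for some }q(t)\in\R^2,\qquad\sum_a\sigma_af_a''(0)\,U_a'(0,t)\,\nu_a=0.
\end{equation}
Given the first condition, the second is the natural boundary condition for the form $\sum_a\sigma_af_a''(0)\int(U_a')^2d\xi$. Energy estimates for difference quotients in time show that $U_a$ is smooth up to $\xi=0$, with uniform bounds near the origin.

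Choose $t_1\in(-2\rho^2,-\rho^2)$ and $t_2\in(\rho^2,2\rho^2)$ with $y(t_i)\le C\eps^2/\rho^2$. Let $\tilde Y$ be the tangent cone of $\Gamma(t_1)$ at $p(t_1)$, with directions $\tilde\tau_a$. For small $\eps$, the slopes of the arcs over $\tilde Y$ are at most $C\rho\eps$ in $B_{4\rho}$ at the times $t_1$ and $t_2$. In $B_{4\rho}\setminus B_\rho$ the same bound and $|V|\le C\eps$ hold for all $t\in[t_1,t_2]$.

Let $\psi$ be a cutoff with support in $B_{4\rho}$ and equal to $1$ on $B_{2\rho}$, which near each ray of $\tilde Y$ depends only on the adapted coordinate $\xi$ of this ray. Since $f'(0)=0$, for $i=1,2$ we have
\[
\mu_{t_i}(\psi)=\mu_{\tilde Y}(\psi)-\sum_a\sigma_aN(\tilde\tau_a)\cdot(p(t_i)-p(t_1))+O(\rho^3\eps^2).
\]
The sum vanishes by \eqref{balance}. By \eqref{ell3}, the term with $\nabla\psi$ in \eqref{D} is also $O(\rho^3\eps^2)$. Hence
\[
\cD(B_{2\rho}\times(t_1,t_2))\le C\rho^3\eps^2,
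\]
with $C$ independent of $\rho$. Choose a good time $\tilde s\in(-\rho^2,\rho^2)$ with $\int_{B_{2\rho}}\kappa^2ds\le C\rho\eps^2$ and $y(\tilde s)\le C\eps^2/\rho^2$. By \eqref{uptovertex}, $C_\rho(p(\tilde s),0)$ is a $C\rho\eps$-cylinder. The claim follows if $C\rho\le\rho^{7/8}$.

\emph{Step 3: Higher regularity.} Since $t_0$ is good, $C_r(p,t)$ is an $O(\sqrt r)$-cylinder for small $r$ and all $|t-t_0|<r^2$. We iterate Step 2. The vertices and directions of the cones converge geometrically, and the interior estimates hold on each annulus. So at every time near $t_0$ the support consists of three arcs meeting at a point $p(t)$ and satisfying \eqref{balance}. They are smooth away from $p(t)$, with
\[
|\kappa(x,t)|\le C|x-p(t)|^{-1/8}.
\]
Their tangents are H\"older continuous with exponent $7/8$ in the parabolic metric.

Let $\tau_a,\nu_a$ now refer to the junction at time $t_0$. As in \cite{DG,GNP}, choose a matrix $\mathcal I$ with $(q\cdot\tau_a)_a=\mathcal I(q\cdot\nu_a)_a$ for all $q\in\R^2$. Write the arcs as
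\[
x\mapsto p+\big(x+(\mathcal Ih)_a\big)\tau_a+h_a\nu_a,\qquad x\ge0\text{ small}.
\]
As the slopes are small, the contraction principle determines $h(x,t)\in\R^3$, and $x=0$ corresponds to $p(t)$. We have $\partial_th,h''\in L^4$, and $h'$ is H\"older continuous with exponent $7/8$. The function $h$ solves a system $\partial_th=\mathbb A(h')h''$, with one linear boundary condition for $h$ and two smooth conditions for $h'$.

The linearization at $h=0$ is the problem of Step 2 with the conditions \eqref{linbc}. It is self-adjoint and dissipative, so it satisfies the Lopatinskii--Shapiro condition; compare \cite[Section 4]{GNP}. We apply Theorem \ref{systems} to the difference quotients of $h$ in time. The only unbounded coefficient is of first order and is dominated by $|h''|\in L^4$. It is absorbed on a small neighborhood, because the $W^{1,2}_4$ norm controls the supremum of the gradient. Thus $\partial_th\in W^{1,2}_4$ locally, and $h''$ is H\"older continuous. Repeated Schauder estimates give smoothness.

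For an endpoint in $P$ the proof is the same, with one arc, a fixed vertex, and the condition $U(0,t)=0$ in place of \eqref{linbc}.
\end{proof}

\subsection{The main result}
\begin{teo}[Global existence with multiplicity one]\label{main}
Let $\varphi^\circ$ be a smooth elliptic anisotropy, let $m$ be a smooth positive even mobility, and let the tensions satisfy \eqref{triangle}. For every network $\Gamma_0$ there is a global flow starting at $\Gamma_0$ in the sense of Definition \ref{defflow}. It has the following properties on a set $\cG$ of times of full measure.
\begin{itemize}
\item[i.)] The number of cells of the Herring network $\Gamma(t)$ is nonincreasing on $\cG\cup\{0\}$. In particular the number of junctions is uniformly bounded.
\item[ii.)] For $t\in\cG$ the flow is a smooth solution of \eqref{flow} in a space-time neighborhood of each point of $\Gamma(t)$, except possibly at junctions of four or more arcs and at points of $P$ where several arcs end.
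\item[iii.)] If all tensions are equal, each junction of $\Gamma(t)$, $t\in\cG$, is a triple junction or a cross.
\end{itemize}
\end{teo}

\begin{rem}[Consequences]\
\begin{itemize}
\item[i.)] Suppose that $\Gamma(t)$, $t\in\cG$, has only triple junctions and exactly one arc at each point of $P$. Then the flow is a classical solution on an open time interval around $t$.
\item[ii.)] By \eqref{balance}, for $t\in\cG$ and $X\in C^1_c(\Omega;\R^2)$ we have
\[
\int_{\Gamma(t)}N\cdot\partial_sX\,\sigma ds=-\int_{\Gamma(t)}m^{-1}V\nu\cdot X\,\sigma ds.
\]
Both integrals are taken over the interfaces of $\chi(t)$, each counted once. Together with \eqref{T} and the energy inequality, this is the BV formulation of \cite{LS,LO,FHLS}, written for an anisotropic energy. If $P=\emptyset$, extension by the outer phase gives a BV solution in the whole plane.
\item[iii.)] The proof works for every initial datum in $\cN_n$. By Lemma \ref{compact}, a classical solution consisting of networks in $K$ has a subsequential limit in $\cN_n$ at its first singular time. Every such solution therefore extends to a global flow, whether a length vanishes or the curvature blows up.
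\end{itemize}
\end{rem}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\Gamma_0$ have $n$ cells, and take the generalized flow of Proposition \ref{genflow} in $\cN_n$. Let $T_1\in[0,\infty]$ be the infimum of its reducible times.

If $T_1$ is finite, it is itself reducible. Indeed, let $t_k\ge T_1$ be reducible times tending to $T_1$, with networks $\hat F_k\in\cN_{n-1}$. By Lemma \ref{compact} a subsequence converges to some $\hat F\in\cN_{n-1}$. Then $\chi(\hat F)=\chi(T_1)$ by \eqref{T}. By \eqref{B},
\[
\mu_{\hat F}(\psi)\le\liminf\mu_{t_k}(\psi)\le\mu_{T_1}(\psi)\qquad\text{for }\psi\ge0.
\]
We discard the flow after $T_1$ and continue with a generalized flow in $\cN_{n-1}$ starting at $\hat F$. The phases are continuous at $T_1$ and the measure can only drop. So \eqref{T} and \eqref{B} hold across $T_1$.

We repeat this procedure. Since $\cN_0$ is empty, it stops after fewer than $n$ restarts. We obtain times $0=T_0\le T_1\le\dots\le T_l=\infty$ such that on $(T_j,T_{j+1})$ the flow is a generalized flow in $\cN_{n-j}$ without reducible times. Let $\cG$ be the set of good times in these intervals.

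By Proposition \ref{multone}, at each $t\in\cG\cap(T_j,T_{j+1})$ the measure $\mu_t$ and the partition $\chi(t)$ are those of a Herring network with exactly $n-j$ cells. So we have a global flow, and i.) and iii.) hold. Statement ii.) is Proposition \ref{smooth}.
\end{proof}

\appendix
\section{Additional proofs}
\begin{lemma}[Flat arcs]\label{holder}
Let $\gamma$ be a curve of finite length, parametrized by arc length, and let $\beta\in(0,1]$. Suppose that every subarc of small diameter $\varrho$ lies within $C\varrho^{1+\beta}$ of the segment joining its endpoints. Then $\gamma\in C^{1,\beta}$.
\end{lemma}
\begin{proof}
The chord of a small subarc $\alpha$ has length at least $\varrho/2$. Let $e(\alpha)$ be its direction. If $\tilde\alpha$ is an initial or final part of $\alpha$ with diameter at least $\varrho/2$, then $|e(\tilde\alpha)-e(\alpha)|\le C\varrho^\beta$. Any subarc of $\alpha$ is reached by a chain of initial parts followed by a chain of final parts, with geometrically decreasing diameters. So the estimate holds for all subarcs. Hence $|\gamma'-e(\alpha)|\le C\varrho^\beta$ almost everywhere on $\alpha$.
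\end{proof}

\begin{lemma}[Removable zero sets, after Rad\'o]\label{rado}
Let $W$ be continuous on a rectangle, and let $R\in L^1$ vanish almost everywhere on $\{W=0\}$. Suppose that $W$ is smooth with $\partial_tW=R$ on $\{W\ne0\}$. Then $\partial_tW=R$ in the sense of distributions.
\end{lemma}
\begin{proof}
Take smooth functions $\eta_k$ vanishing near $0$, with $0\le\eta_k'\le1$ and $\eta_k'\to1$ on $\R\setminus\{0\}$. Pass to the limit in $\partial_t\eta_k(W)=\eta_k'(W)R$.
\end{proof}
In both applications, $R$ vanishes on $\{W=0\}$ because two $W^{2,2}$ functions have the same first and second derivatives almost everywhere on the set where they agree.

\section{Used results}
\begin{teo}[Scalar parabolic equations, see \cite{LSU,Li}]\label{scalar}
Let $c\le b\le C$ and $c\le A'\le C$, with $b$ measurable and $A$ smooth.
\begin{itemize}
\item[i.)] A nonnegative continuous weak solution of $\partial_tW=(bW')'$ on a rectangle which vanishes at an interior point vanishes identically up to that time.
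\item[ii.)] Equation \eqref{graph} on a rectangle has a solution for any continuous parabolic boundary values. Bounded weak solutions are smooth in the interior. For $|u|\le1$, their derivatives on compact subsets are bounded by a constant times $\|u\|_{L^1}$.
\item[iii.)] Let $0\le a\le\frac14$ and $|b_1|\le1$. Let $W\ge0$ be a classical solution of $\partial_tW=bW''+b_1W'$ on $[a,1]\times[-1,0]$ with $W(1,\cdot)\ge1$. Then $W(\xi,t)\ge c_2(\xi-a)$ for $t\ge-\frac12$, where $c_2>0$ depends only on $c$ and $C$. This is the quantitative form of Hopf's lemma.
\end{itemize}
\end{teo}

\begin{teo}[Parabolic systems, see \cite{So}]\label{systems}
Consider a linear second order parabolic system on a half-line, with boundary conditions of order at most one satisfying the Lopatinskii--Shapiro condition. Assume that the principal coefficients are continuous and the others bounded. Assume that the conditions of order zero have constant coefficients, and that those of order one have coefficients with parabolic H\"older exponent greater than $3/4$. Then local a priori estimates hold up to the boundary in the space $W^{1,2}_4$ of functions with one time derivative and two space derivatives in $L^4$. If the coefficients and data lie in the appropriate parabolic H\"older spaces, the corresponding local Schauder estimates hold.
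\end{teo}

\end{document}
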